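\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,textwidth=14cm,textheight=22cm,centering]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.1em,itemsep=3pt}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathrm D}
\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\ord}{ord}

\title[Nonautonomous Briot--Bouquet equations]{A Malmquist theorem for Briot--Bouquet equations of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

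\begin{document}

\begin{abstract}
We determine all transcendental meromorphic functions $f$ that satisfy an
equation $P(z,f,f^{(n)})=0$ with a nonzero polynomial $P$. Such a function
satisfies a first-order algebraic differential equation, or satisfies
$f^{(n)}=af+b$ with rational $a,b$, or $n=2$ and $f$ is obtained from a first
or second Painlev\'e transcendent by an algebraic change of variables. This
is the nonautonomous counterpart of Eremenko's conjecture, recently proved by
Marques and by Eremenko, Ng and Zhang. No assumption is made on the growth of
$f$, on the form of $P$, or on the other solutions of the equation. It follows
that every meromorphic solution has finite order, which extends Gol'dberg's
theorem from $n=1$ to all $n$, and that every entire solution is holonomic.
For solutions with infinitely many poles and $n\geq3$, the derivative may be
replaced by any linear differential operator of order $n$ with rational
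coefficients. The proof bounds the differential order of $f$ by the number of
parameters in its local expansions. A residue identity and a factorization
property of exponential sums then remove the surplus parameters.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The meromorphic solutions of the autonomous equations $P(f,f^{(n)})=0$ are now
known for every $n$. They are the elliptic functions, their degenerations, and
the solutions of $f^{(n)}=af+b$. When $P$ also depends on $z$, translation
invariance is lost and new functions appear, among them the solutions of the
Painlev\'e equations
\begin{equation}\label{eq:painleve}
 w''=6w^2+\zeta,\qquad w''=2w^3+\zeta w+\alpha\qquad(w=w(\zeta),\ \alpha\in\C).
\end{equation}
One might expect further transcendents as $n$ increases. We prove that there
are none.

\subsection{The classification}
A meromorphic function on $\C$ is called transcendental if it is not rational.
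We study the equation
\begin{equation}\label{eq:BB}
 P\bigl(z,f,f^{(n)}\bigr)=0,\qquad 0\neq P\in\C[Z,X,Y],\quad n\geq1.
\end{equation}

\begin{mainthm}[Classification]\label{thm:main}
Let $n\geq1$. A transcendental meromorphic function $f$ on $\C$ satisfies an
equation \eqref{eq:BB} if and only if at least one of the following holds.
\begin{enumerate}
\item The functions $f$ and $f'$ are algebraically dependent over $\C(z)$.
\item One has $f^{(n)}=af+b$ for some $a,b\in\C(z)$.
\item One has $n=2$ and $f=\lambda\,w(\zeta)+\beta$, where $w$ solves one of
the equations \eqref{eq:painleve}, and $\lambda,\beta,\zeta$ are algebraic
functions of $z$ such that $\lambda^2\zeta'$ is a nonzero constant.
\end{enumerate}
\end{mainthm}

The functions in (i) are described by the classical first-order theory. By
the theorem of Malmquist \cite{Malmquist}, in the general form proved in
\cite{EremenkoSurvey}, their irreducible first-order equations have no movable
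branch points. They therefore reduce, over the field of algebraic functions,
to Riccati equations or to elliptic functions of abelian integrals. Thus the
only nonclassical meromorphic functions defined by \eqref{eq:BB}, in any
order, come from \eqref{eq:painleve}.

In the presence of poles we prove more. Write $\DD=d/dz$.

\begin{mainthm}[Reduction to first order]\label{thm:poles}
Let $L\in\C(z)[\DD]$ have order $n\geq1$, $n\neq2$, and let $f$ be meromorphic
on $\C$ with infinitely many poles. If $f$ and $Lf$ are algebraically
dependent over $\C(z)$, then so are $f$ and $f'$.
\end{mainthm}

\subsection{Earlier work and the method}
For autonomous equations, the cases $n=1$ and $n=2$ are due to Briot and
Bouquet \cite{BriotBouquet} and to Picard \cite{Picard}. Solutions with a pole
were classified by Eremenko \cite{Eremenko82} for odd $n$, and by Eremenko,
Liao and Ng \cite{ELN} for all $n$. The entire case, and with it Eremenko's
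conjecture, was settled independently by Marques \cite{Marques} and by
Eremenko, Ng and Zhang \cite{ENZ}. Yanchenko \cite{Yanchenko24} described
entire solutions of equations in which $z$ enters the terms of lower degree,
provided that the leading form is a product of distinct factors
$f^{(n)}-\alpha_jf$. Marques \cite[Section~8.1]{Marques} raises the problem of
a classification for \eqref{eq:BB}, even for a restricted class of
polynomials.

The autonomous proofs do not carry over. In \cite{ELN}, a first integral fixes
the one free coefficient in the Laurent series at a pole, and two poles with
the same series give a period. Equation \eqref{eq:BB} in general has no such
integral and is not invariant under translations. The proofs in
\cite{Marques,ENZ} use the Borel transform of a function of exponential type,
whereas entire solutions of \eqref{eq:BB} can have arbitrarily large order.

We replace periodicity by a dimension count. Suppose that, at a positive
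proportion of points in the sense of Nevanlinna theory, the expansions of $f$
belong to an algebraic family of dimension $s$, the base point being counted
as a parameter. Under a mild bound on degrees, an auxiliary polynomial then
shows that $f$ satisfies an equation of order at most $s$
(Lemma~\ref{lem:counting}). At the poles one has $s\leq2$. If order two is
really needed, the free Laurent coefficient can be sent to infinity. This
produces a solution of
\[
 g^{(n)}=c\,g^{1+n/m}
\]
that has nonzero energy and is a rational function on an algebraic curve. For
$n=2$ such solutions exist, and they include the elliptic limits of the
Painlev\'e transcendents. For even $n\geq4$ we exhibit a differential on the
curve whose residues cannot sum to zero.

When there are only finitely many poles, the essential case is $f=R(h)$ with
$R$ a polynomial over $\C(z)$. We apply the same count at the points where $h$
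meets a critical point of $R$. Two degenerations reduce the required dimension
bound to the fact that no nonzero solution of $y^{(n)}=y$ has a repeated
factor in the ring of exponential sums.

\subsection{Growth, holonomy and Mahler's question}
Gol'dberg \cite{Goldberg} proved that meromorphic solutions of \eqref{eq:BB}
have finite order when $n=1$. This remains true in every order.

\begin{corollary}\label{cor:order}
Every meromorphic solution of \eqref{eq:BB} has finite order. The same holds
for $P(z,f,Lf)=0$ whenever $L\in\C(z)[\DD]$ has order at least three.
\end{corollary}

A function is \emph{holonomic} if it satisfies a nontrivial homogeneous linear
differential equation over $\C(z)$.

\begin{corollary}\label{cor:holonomic}
Every meromorphic solution of \eqref{eq:BB} with finitely many poles is
holonomic.
\end{corollary}

Mahler \cite{Mahler} asked whether a transcendental meromorphic function with
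algebraic Laurent coefficients at all algebraic points can satisfy an
algebraic differential equation. Marques \cite{Marques} showed that any two
derivatives of such a function are algebraically independent over $\C$. We do
not settle Mahler's question. However, when the coefficients lie in one number
field, we obtain independence over $\C(z)$ with no growth hypothesis.

\begin{corollary}\label{cor:arithmetic}
Let $f$ be a transcendental meromorphic function whose Laurent coefficients at
all rational points lie in a fixed number field. For $0\leq r<s$, the
functions $f^{(r)}$ and $f^{(s)}$ are algebraically independent over $\C(z)$.
\end{corollary}

\subsection{Related methods and organization}
Local series were combined with Nevanlinna theory for a nonautonomous
second-order equation by Halburd and Wang \cite{HalburdWang}.
Lemma~\ref{lem:counting} adapts the auxiliary-polynomial method of
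transcendence theory, in the spirit of its use for foliations by McQuillan
\cite{McQuillan} and Bost \cite{Bost}. The position of the free Laurent
coefficient and its relation to the energy are taken from \cite{ELN}. The end
of the proof of Lemma~\ref{lem:torus} is an algebraic form of the exposed-edge
argument of \cite{Marques,ENZ}. The autonomous classification itself is not
used.

Section~\ref{sec:tools} develops the counting argument and the local
expansions. Section~\ref{sec:poles} proves Theorem~\ref{thm:poles}.
Section~\ref{sec:two} treats $n=2$, and Section~\ref{sec:entire} treats
solutions with finitely many poles. Theorem~\ref{thm:main} and the corollaries
are deduced in Section~\ref{sec:proofs}. Sections~\ref{sec:sharp} and
\ref{sec:open} contain examples and open questions.

\section{Value distribution and local expansions}\label{sec:tools}

\subsection{Conventions}
Let $k$ be an algebraic closure of $\C(z)$. Finitely many elements of $k$ are
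single-valued on a connected finite covering $\Omega\to\C$ with finitely many
branch points. We regard the transcendental function $f$ as a function on
$\Omega$, and we enlarge $\Omega$ finitely many times in each proof. The
Nevanlinna functions $m,N,T$ on $\Omega$ are divided by the degree of the
covering.

Besides the first main theorem, we use the following standard facts; see
\cite{Laine}, and \cite{Noguchi,Yamanoi} for coverings. One has
$T(r,u)=O(\log r)$ exactly when $u\in k$. If $u$ is algebraic over
$k(v_1,\dots,v_s)$, then $T(r,u)=O(\sum T(r,v_i)+\log r)$. If $u$ is integral
over $k[v]$, then $m(r,u)=O(m(r,v)+\log r)$. Finally,
\begin{equation}\label{eq:LLD}
 m\bigl(r,u^{(i)}/u\bigr)=O\bigl(\log^+T(r,u)+\log r\bigr)
\end{equation}
outside a set of finite measure, and for all large $r$ if $u$ has finite
order.

A set $E$ of radii is \emph{exceptional} if $\int_Ed\log\log r<\infty$. We
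write $S(r)$ for a quantity that, for every $\varepsilon>0$, is at most
$\varepsilon T(r,f)$ outside an exceptional set. A function $u$ is
\emph{small} if $T(r,u)=S(r)$. The small functions form a differential field
containing $k$, over which $f$ is transcendental. A discrete set
$Z\subset\Omega$ is \emph{negligible} if its counting function, without
multiplicities, satisfies $N(r,Z)=S(r)$. A small function that vanishes on a
non-negligible set is identically zero.

The \emph{differential order} of $f$ is
\[
 \nu=\operatorname{trdeg}_k k(f,f',f'',\dots).
\]
It is the least order of an algebraic differential equation for $f$ over
$\C(z)$. We put $[x]_n=x(x-1)\cdots(x-n+1)$ and $\theta=t\,d/dt$.

\subsection{Counting parameters}
Let $B$ be a finitely generated $\C$-algebra. A Laurent series
$\sum C_lt^l\in B((t))$ is \emph{tame} if $C_l$ is a polynomial of degree
$O(1+|l|)$ in a fixed finite set of generators of $B$. The choice of
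generators does not matter. Sums, products and derivatives of tame series are
tame.

\begin{lemma}[Parameters bound the order]\label{lem:counting}
Let $Z\subset\Omega$ be a non-negligible set, $V$ an affine algebraic set over
$\C$, and $\iota:Z\to V$ a map. Suppose that $\hat z\in\C[V]$ and a tame
series $\hat f\in\C[V]((t))$ specialize at $\iota(w)$, for every $w\in Z$, to
$z(w)$ and to the Laurent expansion of $f$ in $t=z-z(w)$. Then
$\nu\leq\dim V$.
\end{lemma}

\begin{proof}
Put $s=\dim V$ and suppose that $\nu>s$. Then $z,f,\dots,f^{(s)}$ are
algebraically independent over $\C$. Fix an integer $M\geq1$. For a polynomial
$\Phi$ of degree at most $d$ in $s+2$ variables, consider
\[
 \Phi\bigl(\hat z+t,\hat f,\dots,\hat f^{(s)}\bigr)\in\C[V]((t)).
\]
This series has a pole of order $O(d)$. By tameness, its coefficients of index
less than $Md$ have degree $O_M(d)$, so they lie in a fixed subspace of
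$\C[V]$ of dimension $O_M(d^s)$. Their vanishing imposes $O_M(d^{s+1})$ linear
conditions on $\Phi$, which has more than $d^{s+2}/(s+2)!$ coefficients. For
large $d$ there is a nonzero solution.

The function $u=\Phi(z,f,\dots,f^{(s)})$ is nonzero and vanishes to order at
least $Md$ on $Z$. Since $T(r,f^{(i)})\leq(i+1)T(r,f)+S(r)$, we obtain
\[
 Md\,N(r,Z)\leq T(r,u)+O(\log r)\leq d(s+2)^2T(r,f)+S(r).
\]
As $M$ is arbitrary, $Z$ is negligible, a contradiction.
\end{proof}

\subsection{The curve of the equation}
From now until the end of Section~\ref{sec:entire}, let
\[
 L=\DD^n+\sum_{i<n}p_i\DD^i,\qquad p_i\in\C(z),
\]
and let $f$ be a transcendental meromorphic function on $\C$ such that $f$ and
$Lf$ are algebraically dependent over $\C(z)$. Then $1\leq\nu\leq n$. We also
assume that
\begin{equation}\label{eq:nonaffine}
 Lf\notin k+kf.
\end{equation}
This is automatic if $f$ has infinitely many poles, by comparison of pole
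orders.

Let $X$ be the smooth projective curve over $k$ with function field $k(f,Lf)$.
It is defined over $\C(z)$, because $\C(z)$ is algebraically closed in the
field of meromorphic functions on $\C$. An element of $k(X)$ is both a
rational function on $X$ and a meromorphic function on some $\Omega$. It is
small only if it belongs to $k$.

Remove a finite set from $\Omega$, including the branch points, so that $X$
extends to a smooth projective family over the remaining affine curve $U$. We
shrink $U$ whenever needed. In particular, the divisors of the finitely many
functions on $X$ under discussion may be taken to consist of disjoint
sections. The pair $(f,Lf)$ defines a holomorphic section $\phi$ of the family,
and a point $\xi\in X(k)$ defines an algebraic section. Put
\[
 Z_\xi=\{w\in U:\phi(w)=\xi(w)\}.
\]
Statements about $Z_\xi$ are understood up to finite sets. We call $\xi$
\emph{negligible} if $Z_\xi$ is negligible.

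\begin{lemma}\label{lem:picard}
If $X$ has a negligible point, then $X$ has genus zero and has at most two
negligible points.
\end{lemma}

\begin{proof}
We use the following case of Yamanoi's second main theorem
\cite[Theorem~1]{Yamanoi}. For distinct $b_1,\dots,b_q\in k\cup\{\infty\}$,
\begin{equation}\label{eq:SMT}
 (q-2)T(r,f)\leq\sum_{i=1}^q\overline N(r,b_i)+S(r),
\end{equation}
where $\overline N(r,b_i)$ counts the solutions of $f=b_i$ on $\Omega$ without
multiplicity.

Let $g$ be the genus of $X$ and $d$ the degree of $f:X\to\PP^1$. Given $\xi$,
let $u$ be one of $f$, $1/f$ that is regular at $\xi$. For large $M$,
Riemann--Roch gives a nonzero $\psi\in k(X)$ whose poles are bounded by those
of $u^M$ and which vanishes at $\xi$ to order at least $Md-g$. It satisfies a
monic equation over $k[u]$ whose $i$th coefficient has degree at most $iM$.
Hence $T(r,\psi)\leq MT(r,f)+O(\log r)$. Counting zeros of $\psi$ and letting
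$M$ increase, we find
\[
 N(r,Z_\xi)\leq d^{-1}T(r,f)+S(r).
\]
Take $s$ negligible points. Choose the $b_i$ to include their images and all
branch values of $f:X\to\PP^1$. By Riemann--Hurwitz, the $b_i$ have
$d(q-2)+2-2g$ preimages. Now \eqref{eq:SMT} gives
$d(q-2)\leq d(q-2)+2-2g-s$, that is, $s\leq2-2g$.
\end{proof}

\subsection{Expansions at a point of the curve}\label{ss:local}
Fix $\xi\in X(k)$. Let $b\in k$ be the value of $f$ at $\xi$ if that value is
finite, and let $b=0$ if $\xi$ is a pole. Put
\[
 F=f-b,\qquad e=\ord_\xi F\neq0,\qquad j=\ord_\xi LF.
\]
Here $LF=Lf-Lb$ is a nonzero element of $k(X)$, by \eqref{eq:nonaffine}. In
the local parameter $\eta=F^{1/e}$,
\begin{equation}\label{eq:puiseux}
 LF=\sum_{i\geq0}a_i\eta^{j+i},\qquad a_i\in k,\quad a_0\neq0.
\end{equation}
By Eisenstein's theorem on algebraic power series, we may choose $U$ so that
this series is tame over $A=\C[U]$. We also arrange that $A$ contains
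$a_0^{-1}$, $b$ and the $p_i$. The derivation $\DD$ preserves $A$ and raises
degrees by a bounded amount. Thus $a_i^{(l)}$ has degree $O(1+i+l)$, and the
Taylor series of any element of $A$ is tame.

At $w\in Z_\xi$, the parameter $\eta$ becomes a holomorphic germ that vanishes
to some order $\mu\geq1$. With $t=z-z(w)$ and $q=e\mu$, write
\[
 F=\gamma^et^q(1+u),\qquad \eta=\gamma t^\mu(1+u)^{1/e},\qquad
 \gamma\neq0,\quad u=\sum_{l\geq1}u_lt^l.
\]
Dividing \eqref{eq:puiseux} by $\gamma^et^{q-n}$ gives
\begin{multline}\label{eq:local}
 [\theta+q]_n(1+u)+\sum_{i<n}p_i\,t^{n-i}[\theta+q]_i(1+u)\\
 =\sum_{i\geq0}a_i\,\gamma^{j-e+i}\,t^{n+(j-e+i)\mu}(1+u)^{(j+i)/e},
\end{multline}
where $p_i$ and $a_i$ stand for their Taylor series at $w$. There are two
cases.

If $q<0$ or $q\geq n$, then $[q]_n\neq0$. The leading terms give
\begin{equation}\label{eq:balance}
 j<e,\qquad \mu=\frac n{e-j},\qquad a_0(w)\gamma^{j-e}=[q]_n.
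\end{equation}
Adjoin to $A$ the $e-j$ solutions $\gamma\in k$ of $a_0\gamma^{j-e}=[q]_n$.
The points $w$ in question fall into $e-j$ classes, possibly empty. On each
class, $\gamma$ is the value of a fixed unit of $A$. Since $j/e=(q-n)/q$, the
linear part of \eqref{eq:local} is governed by
\[
 \chi(l)=[l+q]_n-[q-1]_n.
\]

If $0<q<n$, the left side of \eqref{eq:local} vanishes at $t=0$, so
$n+(j-e)\mu>0$. We form one class for each value of $q$, regard $\gamma$ as a
parameter, and put $\chi(l)=[l+q]_n$.

In both cases $\mu\leq n$, and \eqref{eq:local} takes the form
\begin{equation}\label{eq:recursion}
 \chi(\theta)u=\Psi\bigl(t,u,\theta u,\dots,\theta^{n-1}u\bigr).
\end{equation}
A monomial of $\Psi$ that contains $t^i$ and $p$ further factors has $i\geq1$
or $p\geq2$. Its coefficient lies in $A[\gamma^{\pm1}]$ and has degree at most
$c(i+p)$, for a constant $c\geq1$.

Regard $u_l$ as a new variable whenever $\chi(l)=0$. For all other $l$,
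equation \eqref{eq:recursion} determines $u_l$ from the preceding
coefficients. Thus $u_l$ is the value of a polynomial $U_l$ in the new
variables over $A[\gamma^{\pm1}]$, depending only on the class. By induction,
$\deg U_l\leq2c(2l-1)$. Indeed, the monomial above contributes degree at most
\[
 c(i+p)+2c\bigl(2(l-i)-p\bigr)\leq2c(2l-1).
\]
Consequently, on each class, the expansions of $f$ are specializations of one
tame series
\begin{equation}\label{eq:universal}
 \hat f=\sum_{l\geq0}\frac{b^{(l)}}{l!}t^l
 +\gamma^et^q\Bigl(1+\sum_{l\geq1}U_lt^l\Bigr).
\end{equation}

It remains to locate the positive roots of $\chi$. For $q\geq n$ there are
none. For $0<q<n$ they are $1,\dots,n-1-q$. For $q=-m<0$,
\[
 \chi(l)=[l-m]_n-(-1)^n[m+n]_n.
\]
The function $|[x]_n|$ is symmetric about $(n-1)/2$, is at most $n!$ on
$[0,n-1]$, and increases for $x\geq n-1$. Also $[m+n]_n>n!$. Hence, for
$q=-m$ and real $l>0$,
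\begin{equation}\label{eq:resonance}
 \chi(l)=0\iff n\text{ is even and }l=2m+n.
\end{equation}

\begin{lemma}\label{lem:jets}
Suppose that $\xi$ is not a pole of $f$, and that the jets
$(z,f,\dots,f^{(n-1)})(w)$, $w\in Z_\xi$, lie in an algebraic subset of
$\C^{n+1}$ of dimension less than $\nu$. Then $\xi$ is negligible.
\end{lemma}

\begin{proof}
The parameter space of \eqref{eq:universal} is $U$ if $q\geq n$, and is
$U\times\C^*\times\C^{n-1-q}$ if $0<q<n$. In either case its map to the space
of jets has finite fibres. The Zariski closure $V$ of the parameters that
occur in a class therefore has dimension less than $\nu$. By
Lemma~\ref{lem:counting}, each of the finitely many classes is negligible.
\end{proof}

\begin{lemma}\label{lem:proximity}
If $j<e$, then $\xi$ is not negligible, and $m(r,\psi)=S(r)$ for every
$\psi\in k(X)$ with no pole other than $\xi$. Moreover, every pole of $Lf$ on
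$X$ is a pole of $f$.
\end{lemma}

\begin{proof}
If $j<e$, then $LF/F$ has a pole at $\xi$, so $\psi$ is integral over
$k[LF/F]$. Thus $m(r,\psi)=S(r)$ by \eqref{eq:LLD}. Since $\mu\leq n$, we also
have $N(r,\psi)=O(N(r,Z_\xi)+\log r)$. By Riemann--Roch we can take
$\psi\notin k$. Such a function is not small, so $Z_\xi$ is not negligible.

If $Lf$ had a pole at a point where $f$ is finite, then $j<0<e$ there, so
$Z_\xi$ would be infinite. At its points $f$ would be holomorphic while $Lf$
had a pole, which is impossible.
\end{proof}

\section{Solutions with infinitely many poles}\label{sec:poles}

For odd $n$, Theorem~\ref{thm:poles} will follow directly from
Lemma~\ref{lem:counting}. For even $n$ we must first study the free
coefficient in \eqref{eq:resonance}.

\subsection{The homogeneous equation}
Let $n$ be even, let $m\geq1$, and put
\[
 \kappa=1+\frac nm,\qquad \ell=2m+n.
\]
By \eqref{eq:resonance}, a Puiseux series $u$ with positive exponents that
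satisfies
\begin{equation}\label{eq:reduced}
 [\theta-m]_n(1+u)=[-m]_n(1+u)^\kappa
\end{equation}
is determined by its coefficient $\sigma$ of $t^\ell$, which is arbitrary. The
corresponding series $t^{-m}(1+u)$ is
\begin{equation}\label{eq:gsigma}
 g_\sigma=t^{-m}\bigl(1+\sigma t^\ell+c_2\sigma^2t^{2\ell}+\cdots\bigr),
\end{equation}
and it solves
\begin{equation}\label{eq:homogeneous}
 \bigl(g^{(n)}\bigr)^m=\bigl([-m]_n\bigr)^m g^{m+n}.
\end{equation}
Define the energy
\[
 H(g)=\frac12\sum_{i=1}^{n-1}(-1)^{i-1}g^{(i)}g^{(n-i)}
      -\frac{g\,g^{(n)}}{\kappa+1}.
\]
The first term has derivative $g'g^{(n)}$, and \eqref{eq:homogeneous} implies
$gg^{(n+1)}=\kappa g'g^{(n)}$. Hence $H(g)'=0$ for every solution of
\eqref{eq:homogeneous}. Taking the constant term for \eqref{eq:gsigma}, and
using $[m+n]_n=\kappa[-m]_n$, we obtain
\begin{equation}\label{eq:energy}
 H(g_\sigma)=H_0\sigma,\qquad
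 H_0=\sum_{i=1}^{n-1}(-1)^{i-1}[-m]_i[m+n]_{n-i}-[-m]_n.
\end{equation}
Every term of $H_0$ is negative, so $H_0\neq0$.

\subsection{A residue obstruction}

\begin{proposition}\label{prop:residue}
Let $n\geq4$ be even. Let $C$ be a smooth projective curve over $\C$, whose
function field carries a nonzero $\C$-linear derivation. If a nonconstant
$g\in\C(C)$ satisfies \eqref{eq:homogeneous}, then $H(g)=0$.
\end{proposition}

\begin{proof}
Suppose that the constant $H=H(g)$ is nonzero. Put $\omega=dg/g'$, so that
$u'=du/\omega$ for every $u\in\C(C)$.

\smallskip
\noindent\emph{Local behaviour.}
At a pole of $\omega$, differentiation does not lower orders, and it sends
regular functions to vanishing ones. Since $\kappa>1$, equation
\eqref{eq:homogeneous} shows that $g$ is regular at such a point. All its
derivatives then vanish there, which gives $H=0$. Hence $\omega$ is
holomorphic.

It follows that the derivative of a function with a pole again has a pole at
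the same point. Where $g$ is regular, $g^{(n)}$ is regular by
\eqref{eq:homogeneous}, and therefore so are $g',\dots,g^{(n-1)}$.

At a pole $p$ of $g$, choose a local parameter $s$ with $\omega=dt$, where
$t=s^{b_p}$ and $b_p\geq1$. The leading terms of \eqref{eq:homogeneous} give
$g=\lambda t^{-m}(1+u)$ with $\lambda^n=1$, and then $u$ satisfies
\eqref{eq:reduced}. Thus $g=\lambda g_\sigma$, where $\lambda$ and $\sigma$
depend on $p$. By \eqref{eq:energy},
\begin{equation}\label{eq:same-energy}
 \lambda^2\sigma=H/H_0
\end{equation}
is the same at every pole.

\smallskip
\noindent\emph{The differential.}
Put $G_i=g^{(i)}/[-m]_i$ and consider
\[
 \Theta=G_1G_n\,(G_2G_{n-2}-G_0G_n)\,\omega.
\]
Its poles are among the poles of $g$. At such a pole, with
$\tau=\sigma t^\ell$,
\[
 G_i=\lambda t^{-m-i}\bigl(1+\alpha_i\tau+c_2\beta_i\tau^2+\cdots\bigr),
 \qquad
 \alpha_i=\frac{[m+n]_i}{[-m]_i},\quad
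 \beta_i=\frac{[3m+2n]_i}{[-m]_i}.
\]
Since $\alpha_1=-\kappa$ and $\alpha_n=\kappa$, we have
$G_1G_n=\lambda^2t^{-\ell-1}(1+O(\tau^2))$. In $G_2G_{n-2}-G_0G_n$ the leading
terms cancel. Using \eqref{eq:same-energy}, we find
\begin{equation}\label{eq:residue}
 \operatorname{Res}_p\Theta=b_p\,(H/H_0)^2(\varphi_2-\varphi_0),\qquad
 \varphi_i=\alpha_i\alpha_{n-i}+c_2(\beta_i+\beta_{n-i}).
\end{equation}

\smallskip
\noindent\emph{The sign.}
The coefficient of $\tau^2$ in \eqref{eq:reduced} gives
$c_2(\beta_n-\kappa)=\kappa(\kappa-1)/2$. Moreover,
\[
 \beta_n=\prod_{i=0}^{n-1}\frac{3m+2n-i}{m+i}\geq\frac{3m+2n}m=2\kappa+1.
\]
Hence $c_2>0$ and
\[
 \varphi_0=\kappa+\frac{\kappa(\kappa-1)}2\cdot
 \frac{\beta_n+1}{\beta_n-\kappa}\leq\kappa+\kappa(\kappa-1)=\kappa^2.
\]
For even $i$ with $2\leq i\leq n$, we have $\beta_i>0$ and
\[
 \alpha_i=\binom{\ell-1}{m+i-1}\Big/\binom{\ell-1}{m-1}
 \geq\binom{\ell-1}{m}\Big/\binom{\ell-1}{m-1}=\kappa.
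\]
Because $n\geq4$, this applies to both $i=2$ and $i=n-2$. Therefore
$\varphi_2>\kappa^2\geq\varphi_0$.

The function $g$ has at least one pole, and the residues \eqref{eq:residue}
are positive multiples of one nonzero number. This contradicts the residue
theorem.
\end{proof}

\subsection{Passage to infinite energy}

\begin{proof}[Proof of Theorem~\ref{thm:poles}]
We may take $L$ monic. Some pole $\xi$ of $f$ on $X$ has infinite $Z_\xi$. By
\eqref{eq:balance}, we have $j<e$, and the points of $Z_\xi$ are poles of one
order $m$. By Lemma~\ref{lem:proximity}, one of the classes $Z\subset Z_\xi$
is not negligible. If $n$ is odd, the series \eqref{eq:universal} has
coefficients in $\C[U]$, by \eqref{eq:resonance}. Lemma~\ref{lem:counting}
then gives $\nu=1$.

Let $n\geq4$ be even, and suppose that $\nu\geq2$. Now
$\hat f\in A[\sigma]((t))$, where $\sigma=U_\ell$. Apply
Lemma~\ref{lem:counting} to the Zariski closure of
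$\{(w,u_\ell(w)):w\in Z\}$ in $U\times\C$. It shows that $\nu=2$ and that this
closure is all of $U\times\C$. Choose a nonzero polynomial $\Phi$ with
$\Phi(z,f,f',f'')=0$. By Zariski density,
\begin{equation}\label{eq:formal-relation}
 \Phi\bigl(z+t,\hat f,\hat f',\hat f''\bigr)=0\quad\text{in }A[\sigma]((t)),
\end{equation}
where the primes denote $d/dt$.

Give $\sigma$ weight $\ell$, $t$ weight $-1$, and $A$ weight zero. Induction
in \eqref{eq:recursion} shows that $\deg_\sigma U_l\leq l/\ell$, and that
monomials of $\Psi$ containing $t$ contribute only terms of degree less than
$l/\ell$. Discarding these monomials turns \eqref{eq:recursion} into
\eqref{eq:reduced}. Hence the part of $\hat f$ of highest weight is
$\gamma^eg_\sigma$, which has weight $m$.

Let $\Phi_0$ be the part of $\Phi$ of highest weight when $f^{(i)}$ has weight
$m+i$ and $z$ has weight zero. Equation \eqref{eq:formal-relation} gives
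\[
 \Phi_0\bigl(z,\gamma^eg_\sigma,\gamma^eg_\sigma',\gamma^eg_\sigma''\bigr)=0.
\]
Evaluating at a general point of $U$, we see that
$g_\sigma,g_\sigma',g_\sigma''$ are algebraically dependent over $\C$. The
differential subfield of $\C(\sigma)((t))$ generated over $\C$ by $g_\sigma$
therefore has transcendence degree at most two. It contains $\sigma$, by
\eqref{eq:energy}. Hence $\sigma,g_\sigma,g_\sigma'$ are algebraically
dependent over $\C$.

Specialize $\sigma$ to a general nonzero complex number. Then
$\C(g_\sigma,g_\sigma')$ is the function field of a curve, it is stable under
$d/dt$, and $H(g_\sigma)\neq0$. This contradicts
Proposition~\ref{prop:residue}.
\end{proof}

\section{Equations of order two}\label{sec:two}

In order two the residue obstruction vanishes identically. We show that a
single solution nevertheless forces the equation to be polynomial in $f$. The
classical resonance conditions of Painlev\'e \cite{GLS} then apply.

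\begin{proposition}\label{prop:two}
Let $L=\DD^2$. If $f$ has infinitely many poles and $\nu=2$, then
Theorem~\textup{\ref{thm:main}(iii)} holds.
\end{proposition}

\begin{proof}
As in the preceding proof, $f$ has a non-negligible pole on $X$.

\smallskip
\noindent\emph{Absence of ramification.}
Suppose that $f:X\to\PP^1$ is ramified at a point $\xi$ with finite value $b$.
On $Z_\xi$ we have $(f,f')=(b,b')$, so $\xi$ is negligible by
Lemma~\ref{lem:jets}. Lemma~\ref{lem:proximity} gives $j\geq e$. Since
$q\geq2$ at every point of $Z_\xi$, this set is empty by \eqref{eq:balance}.
By Lemma~\ref{lem:picard}, $X$ has genus zero.

Assume first that there is a second negligible point. Choose a coordinate $h$
on $X$ whose zero and pole are these two points. Then $\rho=h'/h$ is small,
while $h$ is transcendental over the field of small functions. The
non-negligible pole of $f$ is a point $h=c$ with $c\in k^\times$. Near it,
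\[
 f=a(h-c)^{-p}+\cdots,\qquad (h-c)'=(\rho c-c')+\rho(h-c),
\]
with $a\in k^\times$ and $p\geq1$. The coefficient of $(h-c)^{-p-2}$ in $f''$
is $p(p+1)a(\rho c-c')^2$. It belongs to $k$, because $f''\in k(h)$. Hence
$\rho\in k$ and $\nu=1$, a contradiction.

Otherwise $\xi$ is the only ramification point with finite value. A covering
of $\PP^1$ branched over two points is cyclic, so $f=b+h^e$ for a coordinate
$h$ on $X$. The function $h$ has finitely many zeros on $\Omega$. With
$\rho=h'/h$, Lemma~\ref{lem:proximity} and \eqref{eq:LLD} give
$m(r,h)+m(r,\rho)=S(r)$. By \eqref{eq:balance}, applied at $h=\infty$, either
the poles of $h$ are simple and form two classes, or they are double and form
one class. Consider, respectively, the lists
\[
 1,\ \rho,\ h,\ \rho^2,\ \rho h,\ h^2
 \qquad\text{and}\qquad
 1,\ \rho,\ \rho^2,\ h.
\]
These functions have poles of order at most two. The free coefficient has
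index $2m+2\geq4$, so on each class their Laurent coefficients of index at
most zero are the values at $w$ of fixed elements of $A$. We re-expand these
values by $c(w)=c(z)-tc'(z)+\cdots$. Each function in the list then takes the
form
\[
 c_{-2}(z)t^{-2}+c_{-1}(z)t^{-1}+c_0(z)+O(t),
\]
where the $c_i\in k$ depend only on the function and the class.

Three linear conditions over $k$ make a linear combination vanish on a
non-negligible class. Two more make it regular on the other class, if there is
one. Both lists therefore admit a nontrivial combination with these
properties. It has finitely many poles, so it is small, and hence it is zero.
Thus $h$ and $h'$ are algebraically dependent over $k$. This again contradicts
$\nu=2$.

\smallskip
\noindent\emph{Normalization.}
The covering $f:X\to\PP^1$ is unramified over the affine line, so it has
degree one. By Lemma~\ref{lem:proximity}, $f''$ is a polynomial in $f$ over
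$k$. Its degree $\kappa=1+2/m$ is an integer, so $\kappa=2$ or $3$. Write
$f=\lambda W+\beta$ with $\lambda\in k^\times$ and $\beta\in k$, and let a dot
denote $\lambda^2\DD$. Then
\[
 \ddot W=\lambda^3(f''-\beta''-\lambda''W).
\]
Choose $\lambda$ to normalize the coefficient of $W^\kappa$, and $\beta$ to
remove that of $W^{\kappa-1}$. We obtain
\[
 \ddot W=6W^2+p\qquad\text{or}\qquad\ddot W=2W^3+pW+q,\qquad p,q\in k.
\]
At each pole outside a finite set, use the local variable
$s=\int\lambda^{-2}dz$, chosen to vanish at the pole.

In the first equation,
$W=s^{-2}-\frac1{10}p\,s^2-\frac16\dot p\,s^3+\cdots$, with $p$ and $\dot p$
evaluated at the pole. The coefficient of $s^2$ in the equation forces
$\ddot p=0$ at the pole. An algebraic function with infinitely many zeros
vanishes, so $\ddot p=0$ identically.

In the second equation,
$W=\epsilon s^{-1}-\frac\epsilon6p\,s+\cdots$ with $\epsilon=\pm1$. The
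coefficient of $s$ forces $\epsilon\ddot p+2\dot q=0$ at the pole. Suppose
that only one sign $\epsilon$ occurs infinitely often. Then
$\dot W+\epsilon(W^2+p/2)$ vanishes at all but finitely many poles of $W$.
Since $m(r,W)=S(r)$, this function is small and hence zero, which gives
$\nu=1$. So both signs occur infinitely often, and $\ddot p=\dot q=0$.

If $\dot p=0$, multiplication by $\dot W$ and integration give $\nu=1$.
Therefore $\dot p$ is a nonzero constant, and $\zeta=p/\dot p$ is an algebraic
primitive of $\lambda^{-2}$. After multiplying $\zeta$ and $W$ by suitable
constants, we have $W=w(\zeta)$ locally, where $w$ solves one of the equations
\eqref{eq:painleve}. Solutions of these equations are meromorphic on $\C$
\cite{GLS}, so the identity persists under analytic continuation.
\end{proof}

\section{Solutions with finitely many poles}\label{sec:entire}

\subsection{Reduction to a polynomial composition}

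\begin{lemma}\label{lem:parametrization}
Suppose that $f$ has finitely many poles. Then $f$ has finite order, and
$k(X)=k(h)$ for a function $h$ with one of the following properties.
\begin{enumerate}
\item One has $f\in k[h,h^{-1}]$ and $h'/h\in k$.
\item The function $h$ is meromorphic on $\C$ with finitely many poles, and
\begin{equation}\label{eq:composition}
 f=R(h),\qquad Lf=af+Q(h),
\end{equation}
where $a\in\C(z)$, $R,Q\in\C(z)[T]$, $d=\deg R\geq2$ and $\deg Q<d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The poles of $f$ on $X$ are negligible. By Lemma~\ref{lem:proximity}, the
polar divisor of $Lf$ on $X$ is at most that of $f$. Hence
$|Lf|\leq|z|^c(1+|f|)$ for some $c$ and all large $|z|$. Gronwall's inequality
along rays shows that $f$ has finite order.

By Lemma~\ref{lem:picard}, $X$ has genus zero and $f$ has one or two poles on
$X$. If there are two, choose a coordinate $h$ with its zero and pole there.
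Then $h$ has finite order and finitely many zeros and poles on $\Omega$. Thus
$T(r,h'/h)=O(\log r)$, which gives (i). If there is one pole, it is rational
over $\C(z)$. Choose a coordinate $h\in\C(z,f,Lf)$ with its pole there. This
gives \eqref{eq:composition}, and $d\geq2$ by \eqref{eq:nonaffine}.
\end{proof}

For the rest of this section, let $L=\DD^n$ and suppose that $\nu\geq2$. We
shall reach a contradiction. We have $n\geq2$, and we are in case (ii) of the
lemma. For large $|z|$,
\[
 |Q(h)|\leq|z|^c(1+|f|)^{1-1/d}.
\]
The function $f$ is the sum of a transcendental entire function and a rational
one. Wiman--Valiron theory \cite[Chapter~3]{Laine} therefore provides a
sequence $z\to\infty$ along which $|f|$ exceeds every power of $|z|$ and
$z^nf^{(n)}/f\to\infty$. Since $a$ is rational, \eqref{eq:composition} yields
\begin{equation}\label{eq:irregular}
 z^na(z)\to\infty\qquad(z\to\infty).
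\end{equation}

\subsection{The jet variety at infinity}
Let $Y\subset\mathbb A^n_k$, with coordinates $x_0,\dots,x_{n-1}$, be the
irreducible variety defined by all relations over $k$ among
$f,\dots,f^{(n-1)}$. It has dimension $\nu$. Let $\overline Y$ be its
projective closure. Every component $B$ of
$\overline Y\setminus Y\subset\PP^{n-1}_k$ has dimension $\nu-1$.

\begin{lemma}\label{lem:boundary}
The homogeneous ideal of $B$ is stable under the derivation
\[
 \delta=\partial_z+\sum_{i<n-1}x_{i+1}\frac{\partial}{\partial x_i}
        +ax_0\frac{\partial}{\partial x_{n-1}},
\]
where $\partial_z$ acts on coefficients.
\end{lemma}

\begin{proof}
The differential field $K=k(f,\dots,f^{(n)})$ is finite over $k(Y)$ and
contains $h$. Let $v$ be a discrete valuation of $K$, trivial on $k$, with
centre $B$ on $\overline Y$. Let $u$ be one of $f,\dots,f^{(n-1)}$ of least
valuation, so that $v(u)<0$. We have
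\begin{equation}\label{eq:subdominant}
 v(Q(h))>v(u).
\end{equation}
This is clear if $v(h)\geq0$. Otherwise $v(Q(h))>dv(h)=v(f)\geq v(u)$. In
particular, $v(f^{(n)})\geq v(u)$.

Choose quotients $t_1,\dots,t_{\nu-1}$ of the form $f^{(i)}/u$, $i<n$, that
restrict to a transcendence basis of $k(B)$. Then $v$ is trivial on
$k(t_1,\dots,t_{\nu-1})$. Hence $K$ embeds, compatibly with $v$, in the field
of Puiseux series in $1/u$ over the algebraic closure of
$k(t_1,\dots,t_{\nu-1})$. The derivations $\partial_z$,
$\partial/\partial t_i$ and $u\,\partial/\partial u$ of
$k(t_1,\dots,t_{\nu-1},u)$ extend uniquely to $K$. They act termwise on these
series, so they do not lower $v$. On $K$,
\[
 \DD=\partial_z+\sum_it_i'\frac{\partial}{\partial t_i}
     +\frac{u'}u\,u\frac{\partial}{\partial u},
\]
and $v(t_i')\geq0$, $v(u'/u)\geq0$. Therefore $\DD$ does not lower $v$.

Write $\mathbf f=(f,\dots,f^{(n-1)})$. A form $\Phi$ of degree $p$ vanishes on
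$B$ exactly when $v(\Phi(\mathbf f))>pv(u)$. For such a form,
\[
 (\delta\Phi)(\mathbf f)=\DD\bigl(\Phi(\mathbf f)\bigr)
 -\frac{\partial\Phi}{\partial x_{n-1}}(\mathbf f)\,Q(h)
\]
also has valuation greater than $pv(u)$, by \eqref{eq:subdominant}. Thus
$\delta\Phi$ vanishes on $B$.
\end{proof}

\subsection{A factorization obstruction}
The next lemma is where the special form of the operator $\DD^n$ matters.

\begin{lemma}\label{lem:torus}
Let $C$ be a translation-invariant algebraic subset of the solution space of
$y^{(n)}=y$, of dimension $\nu\geq2$. Then
\[
 \dim\{y\in C:y(0)=y'(0)=0\}\leq\nu-2.
\]
\end{lemma}

\begin{proof}
Translations act diagonally on the basis $\ee^{\omega z}$, $\omega^n=1$. The
Zariski closure of this group is a torus $\TT$ that preserves $C$. Restriction
to the translations identifies $\C[\TT]$ with the ring $\mathcal E$ of
exponential sums whose frequencies lie in $\Z[\ee^{2\pi i/n}]$. This is a ring
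of Laurent polynomials, so it has unique factorization.

Suppose that the set in the statement has a component $\Gamma$ of dimension at
least $\nu-1\geq1$, and choose $0\neq y\in\Gamma$. The fibre over $y$ of the
action map $\TT\times\Gamma\to C$ is nonempty, so it has dimension at least
$\dim\TT-1$. Hence the functions $\tau\mapsto(\tau y)(0)$ and
$\tau\mapsto(\tau y)'(0)$ vanish on a common hypersurface of $\TT$. As
elements of $\mathcal E$, these functions are $y$ and $y'$. They therefore
have a common irreducible factor $p$.

An exponential sum with at least two frequencies has a zero in $\C$, by
Hadamard's theorem. Since $p$ is not a unit, it has a zero, so $p$ does not
divide $p'$. It follows that $p^2$ divides $y$.

Choose a supporting line of the convex hull of the frequencies of $p$ that
contains at least two of them. For $0\neq u\in\mathcal E$, let $u_*$ be the
sum of the terms of $u$ on its supporting line with the same outer normal. The
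map $u\mapsto u_*$ is multiplicative, so $p_*^2$ divides $y_*$. As $p_*$ has a
zero, $y_*$ has a multiple zero. But the frequencies of $y$ lie on a circle,
so $y_*$ has one or two terms, and all zeros of such a sum are simple.
\end{proof}

\begin{lemma}\label{lem:codim}
For every $b\in k$, the set $Y\cap\{x_0=b,\ x_1=b'\}$ has dimension at most
$\nu-2$.
\end{lemma}

\begin{proof}
Otherwise this set has dimension at least $\nu-1\geq1$. Intersecting its
closure with the hyperplane at infinity, we find a component $B$ as above such
that
\begin{equation}\label{eq:large-intersection}
 \dim\bigl(B\cap\{x_0=x_1=0\}\bigr)\geq\nu-2\geq0.
\end{equation}

We now let $z$ tend to infinity. Embed $k$ in the field of Puiseux series in
$1/z$. Let $\mathcal O\subset k$ be the valuation ring and $\mathfrak m$ its
maximal ideal. Put $\lambda=a^{1/n}$ and $y_i=\lambda^{-i}x_i$ for $i<n$. With
the convention $y_n=y_0$,
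\[
 \lambda^{-1}\delta y_i=y_{i+1}-i\lambda'\lambda^{-2}y_i.
\]
By \eqref{eq:irregular}, $(z\lambda)^{-1}\in\mathfrak m$. Hence
$\lambda'\lambda^{-2}\in\mathfrak m$, and $\lambda^{-1}c'\in\mathfrak m$ for
all $c\in\mathcal O$. Thus $\lambda^{-1}\delta$ preserves
$\mathcal O[y_0,\dots,y_{n-1}]$, and modulo $\mathfrak m$ it becomes the
linear vector field of the equation $y^{(n)}=y$.

For a homogeneous ideal $I\subset k[y]$, let $I_\infty\subset\C[y]$ be the
reduction of $I\cap\mathcal O[y]$. In each degree, $I\cap\mathcal O[y]$ is a
direct summand of a finite free $\mathcal O$-module. Therefore $I$ and
$I_\infty$ have the same Hilbert function.

Let $I$ be the ideal of $B$. The cone $C\subset\C^n$ defined by $I_\infty$ has
dimension $\nu$. By Lemma~\ref{lem:boundary}, each graded piece of $I_\infty$
is stable under the linear vector field, and hence under its flow. So $C$ is
translation-invariant when $\C^n$ is identified with the solution space of
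$y^{(n)}=y$ through initial values. The same reduction applied to
$I+(y_0,y_1)$, together with \eqref{eq:large-intersection}, gives
$\dim(C\cap\{y_0=y_1=0\})\geq\nu-1$. This contradicts Lemma~\ref{lem:torus}.
\end{proof}

\begin{proposition}\label{prop:entire}
Let $L=\DD^n$. If $f$ has finitely many poles and satisfies
\eqref{eq:nonaffine}, then $\nu=1$.
\end{proposition}

\begin{proof}
Continue to suppose that $\nu\geq2$. Let $\xi$ be a zero of $dR/dT$, and let
$b$ be the corresponding critical value. On $Z_\xi$ we have $f=b$ and $f'=b'$.
After shrinking $U$, Lemma~\ref{lem:codim} shows that the jets of $f$ on
$Z_\xi$ lie in an algebraic family over $U$ with fibres of dimension at most
$\nu-2$. Its total dimension is at most $\nu-1$, so $\xi$ is negligible by
Lemma~\ref{lem:jets}.

The pole of $f$ on $X$ is also negligible. By Lemma~\ref{lem:picard}, $R$
therefore has only one finite critical point, and
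$F=f-b=c_1(h-c_0)^d$ with $c_0,c_1\in k$. The zeros and poles of $F$ form a
negligible set. Hence $F'/F$ is small, and so is $F^{(n)}/F$. The latter
function lies in $k(X)$, so it lies in $k$. This contradicts
\eqref{eq:nonaffine}.
\end{proof}

\section{Proof of the classification and its consequences}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ satisfy \eqref{eq:BB}. If $f^{(n)}=af+b$ with $a,b\in k$, then $a$ and
$b$ are unique, because $f$ is transcendental. They are therefore
single-valued, and (ii) holds. Otherwise \eqref{eq:nonaffine} is satisfied. If
$\nu=1$, then (i) holds. If $\nu\geq2$, then $f$ has infinitely many poles by
Proposition~\ref{prop:entire}. Theorem~\ref{thm:poles} gives $n=2$, and
Proposition~\ref{prop:two} gives (iii).

Conversely, in case (i) every derivative of $f$ is algebraic over $\C(z,f)$,
and case (ii) is clear. In case (iii), the coefficient of $w'(\zeta)$ in $f''$
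is $(\lambda^2\zeta')'/\lambda=0$. Hence $f''\in k[f]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
We may assume that $f$ is transcendental. If $Lf\in k+kf$, then $f$ has
finitely many poles and Gronwall's inequality applies. Otherwise, if $f$ has
finitely many poles, Lemma~\ref{lem:parametrization} applies. If $\nu=1$,
Gol'dberg's theorem \cite{Goldberg} gives finite order.

By Theorem~\ref{thm:poles}, only the situation of Proposition~\ref{prop:two}
remains. Solutions of \eqref{eq:painleve} have finite order \cite{GLS}, and
$\zeta$ is algebraic. Hence $N(r,f)=O(r^c)$ for some $c$. Also $m(r,f)=S(r)$,
by Lemma~\ref{lem:proximity}. Thus $T(r,f)=O(r^c)$ outside an exceptional set.
Such a set contains no interval $[r,r^2]$ with $r$ large, so $f$ has finite
order.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:holonomic}]
Rational functions and solutions of inhomogeneous linear equations over
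$\C(z)$ are holonomic. By Proposition~\ref{prop:entire}, we may therefore
assume that $\nu=1$ and $f'\notin k+kf$. Apply
Lemma~\ref{lem:parametrization} with $L=\DD$. The field $k(h)=k(f,f')$ is
stable under $\DD$.

In case (i) of that lemma, $f\in k[h,h^{-1}]$ and $h'\in kh$. In case (ii),
$f\in k[h]$, and we claim that $h'\in k+kh$. If not,
Lemma~\ref{lem:proximity} applies to $h$ in place of $f$. Since $h$ has
finitely many poles, it shows that $h'\in k(h)$ has no pole except possibly a
simple one at $h=\infty$. This proves the claim. In both cases, $f$ lies in a
$\DD$-stable space spanned by finitely many powers of $h$ over a finite
extension of $\C(z)$. Hence $f$ is holonomic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arithmetic}]
The hypotheses pass to derivatives, so we may take $r=0$. Let $\mathbb K$ be
the number field, and suppose that $P(z,f,f^{(s)})=0$ with $P\neq0$. The
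expansion at the origin turns this relation into a linear system over
$\mathbb K$ for the coefficients of $P$. As in \cite[Corollary~5.2]{Marques},
we may therefore take $P$ over $\mathbb K$. Choose it of least degree in $Y$,
so that $\Delta=P_Y(z,f,f^{(s)})\neq0$. The ring
\[
 \mathbb K\bigl[z,f,\dots,f^{(s)},\Delta^{-1}\bigr]
\]
is stable under $\DD$ and has transcendence degree at least two. Its
generators have finite order by Corollary~\ref{cor:order}. Under these
conditions, the Schneider--Lang theorem \cite[Chapter~III]{Lang} states that
there are only finitely many points at which all generators are finite and
take values in $\mathbb K$. But every rational number outside a discrete
subset of $\C$ is such a point.
\end{proof}

\section{Sharpness of the statements}\label{sec:sharp}

No alternative in Theorem~\ref{thm:main} can be omitted. The logarithmic
derivative of the Airy function satisfies (i), and its infinitely many poles
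exclude (ii) for every $n$. For $n\geq3$ and $\omega=\ee^{2\pi i/n}$, the
function $\ee^z+\ee^{\omega z}$ satisfies (ii) and has differential order two.
Solutions of the first Painlev\'e equation have infinitely many poles and
satisfy no first-order equation \cite{GLS}.

Order two is also exceptional for growth. Let $\wp$ be a Weierstrass function
with $g_2=0$ and $g_3\neq0$. Then $f=\ee^{2z}\wp(\ee^z)$ has infinite order and
satisfies
\[
 f''-5f'+6f=6f^2.
\]
Thus the second assertion of Corollary~\ref{cor:order} fails for operators of
order two.

Finally, Theorem~\ref{thm:poles} requires its hypothesis on poles. Marques
\cite[Example~8.1]{Marques} gives an operator $L$ of order four such that $f$
and $Lf$ are algebraically dependent for $f=h^2+h$, where
$h=\ee^z+\ee^{iz}$. This function has differential order two and satisfies
\eqref{eq:nonaffine}.

\section{Open questions}\label{sec:open}

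\subsection{Entire solutions for general operators}
The last example is holonomic. We do not know whether
Corollary~\ref{cor:holonomic} holds for $P(z,f,Lf)=0$ with arbitrary
$L\in\C(z)[\DD]$. Lemma~\ref{lem:parametrization} reduces the question to
\eqref{eq:composition}. The proof of Lemma~\ref{lem:torus} breaks down when
the limiting characteristic roots are multiple, or when three of them are
collinear.

\subsection{Mahler's question without a fixed number field}
For relations of the form \eqref{eq:BB}, Theorem~\ref{thm:main} reduces
Mahler's question to first-order equations, the linear equations
$f^{(n)}=af+b$, and the two equations \eqref{eq:painleve}. What remains is
arithmetic. One would need a transcendence theorem for these solutions that
allows the degrees of their values to be unbounded, and the Schneider--Lang
theorem does not provide one.

\end{document}
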